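\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cj}[thm]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\HP}{\mathcal{H}_{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Tm}{\mathcal{T}_{\mathrm{mult}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Junctions and Brakke's Inequality]{Junctions, Fattening, and Equality in Brakke's Inequality}
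\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonfattening level set flow carries a canonical Brakke flow. This flow is conjectured to have a small singular set, to have no mass drop, to satisfy Brakke's inequality with equality, and to agree with the inner and outer flows. We prove in every dimension that all four statements hold unless the points with a higher multiplicity planar tangent flow have positive parabolic $n$-dimensional measure. In particular, they all follow from the multiplicity one conjecture. The main step needs no assumption on multiplicity: in a nonfattening flow, the points with no planar tangent flow have parabolic $n$-dimensional measure zero. We also prove a case of the multiplicity one conjecture. At a point where all tangent flows are planar, their multiplicity is at most one for positive times.
\end{abstract}
\maketitle

\section{Introduction}

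A closed hypersurface in $\R^{n+1}$ moving by mean curvature becomes singular in finite time, and its motion must then be continued by a weak solution. Level set flow is unique, but it may fatten. Brakke flow is well suited to blow-up arguments, but it may lose more area than its mean curvature accounts for. Ilmanen \cite{Ilm94} attached a canonical Brakke flow to each nonfattening level set flow and conjectured that no such loss occurs for it.

Metzger-Schulze \cite{MS} proved this for mean convex flows. Payne \cite{Pay} showed that, under natural assumptions, the mass is continuous exactly when multiplicity one holds almost everywhere in each time slice. He obtained equality in Brakke's inequality under the further assumption that there are only countably many singular times. In $\R^3$, Bamler-Kleiner \cite{BK} proved the multiplicity one conjecture, bounded the dimension of the singular set, and showed that the inner and outer flows agree until the level set flow fattens. Their proof uses a bound on the genus.

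In higher dimensions there is a second difficulty besides multiplicity. A pair of crossing hyperplanes has multiplicity one and is a limit of embedded minimal hypersurfaces, namely products of Scherk surfaces with $\R^{n-2}$. Stratification allows the points with such a static \emph{junction} as tangent flow to fill a set of parabolic dimension $n+1$. Such a set is negligible in each time slice, but it is large enough to carry a continuous loss of mass.

We show that junctions cannot persist without fattening (Theorem \ref{thm:nonplanar}). As a result, the multiplicity one conjecture implies the other conjectures considered in \cite{Pay}, in every dimension (Theorem \ref{thm:main}). We also show that planar multiplicity disappears instantly at any point where all tangent flows are planar (Theorem \ref{thm:planar}). We do not prove the full multiplicity one conjecture, so for $n\ge3$ the other conjectures remain conditional on it.

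\subsection{Definitions and Conjectures}

Throughout, $n\geq2$. Let $M_0=\partial D_0$ be a smooth closed embedded hypersurface, with $D_0$ bounded and open. Let $u$ solve the level set equation, where $u(\cdot,0)$ is smooth, positive in $D_0$, negative outside $\overline{D_0}$, constant outside a compact set, and has nonzero gradient on $M_0$. Following \cite{Pay}, the \textbf{General Assumption} holds for $t<T$ if
$$\cH^{n+1}(\{u(\cdot,t)=0\})=0,\qquad \mu_t=\cH^n\lfloor\partial^*\{u(\cdot,t)>0\}\qquad\text{for }0\le t<T.$$
Then $\mu_t$ is an integral Brakke flow \cite[11.4]{Ilm94}.

A spacetime point is \emph{regular} if the flow is smooth with multiplicity one in a full neighborhood of it. The other points of the spacetime support with $0<t<T$ form $\sing\mu$. We write $\HP^s$ for Hausdorff measure in the parabolic metric. The \emph{outer} and \emph{inner flows} are the spacetime boundaries of $\{u\ge0\}$ and $\{u\le0\}$.

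The following conjectures are collected in \cite{Pay}, and go back to \cite{Ilm94,Ilm95,MS,HW20}. Each is made under the General Assumption.

\begin{cj}[Multiplicity One]\label{cj:mult}
Every tangent flow of $\mu_t$ has multiplicity one.
\end{cj}

\begin{cj}[Better Partial Regularity]\label{cj:reg}
$\cH^n(\sing\mu)=0$.
\end{cj}

\begin{cj}[No Mass Drop]\label{cj:drop}
The mass of $\mu_t$ is continuous in $t$.
\end{cj}

\begin{cj}[Brakke Equality]\label{cj:eq}
For $\phi\in C^2_c(\R^{n+1})$ and $0\le t_1\le t_2<T$,
\begin{equation}\label{eq:equality}
\mu_{t_2}(\phi)-\mu_{t_1}(\phi)=\int_{t_1}^{t_2}\!\!\int-\phi|H|^2+\nabla\phi\cdot H\,d\mu_t\,dt.
\end{equation}
\end{cj}

This contains Ilmanen's conjecture that the differential form of Brakke's inequality is an equality for almost every time.

\begin{cj}[Uniqueness of Nonfattening Flows]\label{cj:disc}
The level set flow, the inner flow and the outer flow coincide for $t<T$.
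\end{cj}

Here fattening is understood in the sense of measure, as in the General Assumption. The version in \cite{HW20,Pay} uses the first time at which the level set has interior.

\subsection{Statements of Results}

A tangent flow is \emph{planar} if for $t<0$ it is a fixed hyperplane with constant multiplicity. Define
$$\Tm:=\{(x,t): 0<t<T,\ \text{some tangent flow at $(x,t)$ is planar of multiplicity}\ge2\}.$$

\begin{thm}\label{thm:main}
Suppose that the General Assumption holds for $t<T$ and that $\HP^n(\Tm)=0$. Then:
\begin{enumerate}
\item $\HP^n(\sing\mu)=0$.
\item The Brakke equality \eqref{eq:equality} holds.
\item If $\nu_t$ is an integral Brakke flow with $\nu_0=\mu_0$ and $\nu_t\ge\mu_t$ for $t<T$, then $\nu_t=\mu_t$ for $t<T$.
\item The level set flow, the inner flow, the outer flow and the spacetime support of $\mu$ coincide for $t<T$.
\end{enumerate}
In particular, Conjecture \ref{cj:mult} implies Conjectures \ref{cj:reg}, \ref{cj:drop}, \ref{cj:eq} and \ref{cj:disc}.
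\end{thm}

Conclusion (3) applies to every flow produced from $M_0$ by elliptic regularization. The results on level set flow in \cite{Pay} take (4) as a hypothesis.

Theorem \ref{thm:main} rests on the next result, which assumes nothing about multiplicity or about the smoothness of the initial data.

\begin{thm}\label{thm:nonplanar}
Let $u$ be a continuous solution of the level set equation. Let $\{\mu_t\}_{0\le t<T}$ be an integral $n$-dimensional Brakke flow in $\R^{n+1}$ with compact support and finite mass. Suppose that its spacetime support lies in $\{u=0\}$ and misses the interior of $\{u=0\}$. Then the points of the support with $0<t<T$ which have no planar tangent flow form a set of $\HP^n$ measure zero.
\end{thm}

This covers every integral Brakke flow inside a nonfattening level set flow. It also covers Brakke flows supported in the inner or outer flow when there is fattening. For arbitrary Brakke flows, White's stratification theorem \cite{Wh97} bounds the dimension of the same set by $n+1$, and two crossing spheres show that this bound is sharp.

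The next theorem treats the opposite situation, in which all tangent flows are planar.

\begin{thm}\label{thm:planar}
Suppose that the General Assumption holds for $t<T$. Let $X$ be a point with time in $(0,T)$ at which every tangent flow is planar. Then every tangent flow at $X$ has multiplicity at most one for $t>0$. In particular, if one of them is static, then $X$ is regular.
\end{thm}

Let $m$ be the \emph{defect measure} of the flow, that is, the nonnegative measure on spacetime by which Brakke's inequality fails to be an equality; see \eqref{eq:defect}. Let $\cN$ be the set of points which have both a planar and a nonplanar tangent flow. It is empty if tangent flows are unique.

\begin{cor}\label{cor:defect}
Suppose that the General Assumption holds for $t<T$. There is $C=C(M_0)$ such that
$$C^{-1}\,\HP^n\lfloor(\sing\mu\setminus\cN)\ \le\ m\ \le\ C\,\HP^n\lfloor\Tm .$$
In particular $\HP^n(\sing\mu\setminus\cN)<\infty$. If $\HP^n(\cN)=0$, then the following are equivalent:
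\begin{enumerate}
\item $\HP^n(\Tm)=0$,
\item $\HP^n(\sing\mu)=0$,
\item the Brakke equality \eqref{eq:equality} holds.
\end{enumerate}
\end{cor}

\subsection{Method of Proof}

We measure the distance $d$ from the flow to the set $\{|u|\ge\delta\}$. Let $X=(x_0,t_0)$ be a point at which all tangent flows are static cones, and follow $d$ forward from $X$, near $x_0$ at the times $t_0+r^2$. For fixed $\delta$ the ratio $d/r$ is large when $r$ is small. Because there is no fattening, for fixed $r$ it tends to zero with $\delta$. We prove that when $r$ doubles, this ratio drops by at most a bounded factor, and that it rises by an arbitrarily large factor if the flow is near a junction at scale $r$. So the junction scales have lower density zero, which bounds the dimension of the set of such $X$ with no planar tangent flow. The points with a nonstatic tangent flow are treated by a density argument for the dissipation measure.

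Following the growth of a one-sided perturbation across scales is an idea of Hardt-Simon \cite{HS}, used for mean curvature flow in \cite{CCMS}. The difficulty here is that nothing is known about the flow near a junction, and its sheets may have multiplicity. We therefore insert a smooth flow, in one more dimension, into the gap between the flow and $\{|u|\ge\delta\}$. It comes from the regularization of Evans-Spruck \cite{ES} and carries a positive Jacobi field. If $d$ does not grow, this field bounds the curvature of part of the smooth flow in $L^2$, much as stability does for minimal hypersurfaces \cite{SS}. That part must then pass straight through the junction. It cuts the original flow into two nearly stationary pieces, each lying in a half-space, which is impossible.

For Theorem \ref{thm:planar} we remove the thin layers of the flow in a tiny ball and restart. The resulting hole persists at all larger scales, whereas nonfattening forces the restarted flow to stay close to the original one. Expanding holes go back to Brakke \cite{Bra} and were used by White \cite{Wh00}. The closest argument is that of Stuvard-Tonegawa \cite{ST}, who construct nontrivial Brakke flows out of flat singular points of minimal surfaces, given a rate of convergence to the plane; see also \cite{Mot}. We need no rate.

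\subsection{Outline of the Paper}

Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:distance} we prove a Harnack inequality for the distance between two flows. In Section \ref{sec:junction} we show that this distance grows at a junction. The theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We write $P_r(X)=B_r(x)\times(t-r^2,t+r^2)$ for $X=(x,t)$. For a hyperplane $S$, let $\nabla^S$ be the component of the gradient along $S$, and set
$$L_S\phi:=\partial_t\phi-\tr_SD^2\phi .$$
On a smooth mean curvature flow with tangent plane $S$, this is the heat operator applied to the restriction of $\phi$.

\subsection{Brakke Flow}

All Brakke flows are integral and have codimension one. We refer to \cite{Bra,Ilm94,Ilm95,Wh97} for the standard facts in this subsection. We write $\mu$ for the spacetime measure $d\mu_t\,dt$, $\cM$ for its support, $\cM_t$ for the time slices of $\cM$, and $\Theta$ for the Gaussian density.

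Away from its initial time, a flow of finite mass has bounded area ratios: $\mu_t(B_r(x))\le\Lambda r^n$. Under the General Assumption this holds for all $t\ge0$. By the clearing out lemma,
\begin{equation}\label{eq:clearing}
\mu_{t-r^2}(B_{Cr}(x))\ge cr^n\qquad\text{for }x\in\cM_t .
\end{equation}
A sequence of flows with uniformly bounded area ratios has a subsequence which converges at every time to a Brakke flow. Away from the initial time the supports converge and $\Theta$ is upper semicontinuous. The associated varifolds, integrated in time, also converge; see \cite{LW}. We fix a metric inducing weak convergence of the measures $\mu$.

By Brakke's inequality there is a nonnegative measure $m$ such that the \emph{dissipation} $\cD:=|H|^2\mu+m$ satisfies
\begin{equation}\label{eq:defect}
\int\phi\,d\cD=\int\partial_t\phi+\nabla\phi\cdot H\,d\mu=\int L_{T_x\mu_t}\phi\,d\mu
\end{equation}
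for all $\phi\in C^2_c(\R^{n+1}\times(0,T))$. The total mass of $\cD$ is at most that of $\mu_0$, and $m$ vanishes on the regular set. The last expression in \eqref{eq:defect} shows that
\begin{equation}\label{eq:Dbound}
\cD(P_r(X))\le C(n,\Lambda)\,r^n\quad\text{for small }r,
\end{equation}
and that the dissipation measures of convergent flows converge.

Let $\mu^{X,r}$ be the flow obtained by translating $X$ to the origin and dilating parabolically by $1/r$. Tangent flows at $X$ are the limits of $\mu^{X,r}$ as $r\to0$. They are defined for all $t\in\R$ and are self-similar for $t<0$. A \emph{static cone} is a flow which equals one nonzero stationary integral cone $\bC$ at all times. If $\cD(P_r(X))=o(r^n)$ at a point $X\in\cM$, then every tangent flow at $X$ is a static cone. If $\mu^j$ converges to a static cone $\bC$, then $\cD^j\to0$ locally. In that case
\begin{equation}\label{eq:static}
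|H|^2\mu^j\to0\ \text{ locally},\qquad\text{and}\qquad\mu^j_t\to\bC\ \text{ locally uniformly in }t.
\end{equation}

The \emph{spine} of $\bC$ is the set of points where the density is at least that at the origin. It is a linear subspace, and $\bC$ is invariant under translation along it. We call $\bC$ a \textbf{junction} if its spine has dimension at least $n-2$ and its support is not a hyperplane. A stationary integral $1$-varifold in $S^2$ is a finite union of geodesic arcs \cite{AA}. So the support of a junction lies in finitely many hyperplanes.

\subsection{Level Set Flow}

A \emph{weak set flow} is a closed subset $\cK$ of $\R^{n+1}\times[t_0,\infty)$ such that every smooth closed mean curvature flow which is disjoint from $\cK$ at some time remains disjoint from it. This is a local property, and it passes to limits. Supports of Brakke flows are weak set flows. So are the closed sublevel and superlevel sets of a solution $u$ of the level set equation, and a weak set flow which starts in one of these sets stays in it. We use the following facts \cite{Ilm94,HW23,Wh24}.

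\begin{enumerate}
\item[(W1)] If $\chi$ is smooth and $\chi|_{\cK}$ has a local maximum at a point with $t>t_0$ and $\nabla\chi\neq0$, then $L_S\chi\ge0$ there for $S=(\nabla\chi)^\perp$.
\item[(W2)] For $s<t$, every point of $\cK_t$ lies within $\sqrt{2n(t-s)}$ of $\cK_s$.
\item[(W3)] Two weak set flows which are a positive distance apart at some time remain disjoint.
\item[(W4)] If $\cK$ lies in a closed half-space for $t\le t_1$ and $\cK_{t_1}$ meets the bounding hyperplane, then $\cK_t$ contains that hyperplane for $t_0\le t<t_1$.
\end{enumerate}

To see (W4), let the half-space be $\{x_{n+1}\le0\}$, and suppose that $\cK_t$ misses a point of the hyperplane. Then there is a compactly supported $g\le0$, not identically zero, such that $\cK_t$ is at positive distance from $\{x_{n+1}\ge g+\eps\}$ for every $\eps>0$. The graphical flow of $g$ becomes negative everywhere. By (W3), $\cK_{t_1}$ misses the hyperplane.

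\subsection{Elliptic Regularization}

We use Ilmanen's existence theorem in the following form.

\begin{thm}[{\cite[8.1]{Ilm94}}]\label{thm:ilmanen}
Let $F\subset\R^{n+1}$ be a bounded set of finite perimeter. There are a Brakke flow $\nu_t$ with $\nu_0=|D1_F|$ and integer valued, compactly supported BV functions $\chi_t$, continuous in $t$ with respect to $L^1$, such that $\chi_0=1_F$ and $|D\chi_t|\le\nu_t$ for all $t\ge0$.
\end{thm}

The function $\chi$ is locally constant in spacetime off the support of $\nu$. We will need one consequence of this.

\begin{enumerate}
\item[(W5)] If $\cK$ is a weak set flow and $1_F$ equals a constant $c$ near $\cK_0$, then $\cK$ misses the support of $\nu$, and $\chi=c$ near $\cK$.
\end{enumerate}

The first assertion is (W3). The part of $\cK$ where $\chi\ne c$ is then open and closed in $\cK$, so it is a weak set flow. It is empty initially, and hence always.

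\section{The Distance Between Two Flows}\label{sec:distance}

In this section $\cK$ is a weak set flow and $d(x,t)=\dist(x,\cK_t)$. The function $d$ is lower semicontinuous and $1$-Lipschitz in $x$. By (W2),
\begin{equation}\label{eq:onesided}
d(x,s)\le d(x,t)+\sqrt{2n(t-s)}\qquad\text{for }s<t.
\end{equation}

\subsection{A Localized Avoidance Principle}

We call a function on an open subset of spacetime a \emph{supersolution} if it satisfies $L_Sf\ge0$ in the viscosity sense for every hyperplane $S$. Subsolutions are defined in the same way. Each $L_S$ is linear with constant coefficients, so for locally bounded $f$ these inequalities also hold in distributions \cite{Ish} and are preserved by mollification.

The next two lemmas are variants of the inequality for the logarithm of the separation in \cite{BK} and of Ilmanen's localized avoidance principle \cite[Appendix C]{CCMS}.

\begin{lem}\label{lem:log}
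Suppose that a smooth function $\varphi$ touches $d$ from below at a point where $d>0$. Then at that point $|\nabla\varphi|=1$, and for every hyperplane $S$,
$$L_S\log\varphi\ \ge\ \big(1-|\nabla^S\varphi|^2\big)\,|\nabla^S\log\varphi|^2 .$$
In particular $\log d$ is a supersolution on $\{d>0\}$.
\end{lem}

\begin{proof}
Let $(x_1,t_1)$ be the point, let $p_1\in\cK_{t_1}$ be nearest to $x_1$, and let $e=(x_1-p_1)/|x_1-p_1|$. Since $\varphi(x,t_1)\le|x-p_1|$, we have $\nabla\varphi=e$. Let $O$ be the rotation through an angle $\alpha\le\pi/2$ which takes $e^\perp$ to $S$ and fixes $e^\perp\cap S$. Then $\sin\alpha=|\nabla^S\varphi|$. Put $G(p)=x_1+O(p-p_1)$ and
$$\chi(p,t)=\varphi(G(p),t)-|G(p)-p| .$$
Near $(p_1,t_1)$ we have $\chi\le0$ on $\cK$, with equality at that point. There $\nabla\chi=O^Te-(O-I)^Te=e$. By (W1),
$$0\le L_{e^\perp}\chi=L_S\varphi+\frac{(1-\cos\alpha)^2}{\varphi}\le L_S\varphi+\frac{|\nabla^S\varphi|^4}{\varphi}.$$
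The claim follows because $L_S\log\varphi=L_S\varphi/\varphi+|\nabla^S\log\varphi|^2$.
\end{proof}

A \emph{barrier} is a smooth function $\psi$ on $\R^{n+1}\times[t_1,t_2]$ such that $\{\psi\ge0\}$ is compact, and such that on $\{\psi=0\}$ we have $\nabla\psi\ne0$ and $L_{(\nabla\psi)^\perp}\psi<0$.

\begin{lem}\label{lem:avoid}
For each barrier $\psi$ there is $c>0$ with the following property. Let $\mu$ be a Brakke flow whose support misses $\cK$, and let $0<\la\le1$. If $d\ge\la$ on $\cM\cap\{\psi\ge0\}$ at time $t_1$, then $d\ge c\la\psi^8$ on $\cM\cap\{\psi\ge0\}$.
\end{lem}

\begin{proof}
There is $C$ such that $\psi L_S\psi\le|\nabla^S\psi|^2+C\psi^2$ on $\{\psi\ge0\}$ for all $S$. Indeed, $L_S\psi<0$ if both $\psi$ and $|\nabla^S\psi|$ are small, and in the other cases the inequality follows by compactness. Let
$$\sigma=c_0\la e^{-8C(t-t_1)}\psi_+^8,$$
with $c_0$ so small that $\sigma\le\la/2$ and $|\nabla\sigma|\le1/3$. Then $L_S\log\sigma\le\frac14|b|^2$ where $\sigma>0$, with $b=\nabla^S\log\sigma$.

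We claim that $f=(\sigma/d-1)_+$ is a subsolution on $\{d>0\}$. It suffices to check this where $\sigma>d$. Put $a=\nabla^S\log d$ and $s=|\nabla^Sd|^2$. By Lemma \ref{lem:log} we have, in the viscosity sense,
$$L_S(\sigma/d)\le\frac{\sigma}{d}\Big(\tfrac14|b|^2-(1-s)|a|^2-|a-b|^2\Big).$$
If $s\le1/2$, the right side is nonpositive because $\frac12|a|^2+|a-b|^2\ge\frac13|b|^2$. If $s>1/2$, then $|b|\le1/(3d)\le|a|/2$, so $|a-b|\ge|b|$ and it is again nonpositive.

The function $f$ vanishes near $\cM_{t_1}\times\{t_1\}$. Applying Brakke's inequality to its mollifications gives $f=0$ almost everywhere with respect to $\mu$. By \eqref{eq:clearing} and \eqref{eq:onesided}, $d\ge\sigma$ everywhere on $\cM$.
\end{proof}

\subsection{A Harnack Inequality}

For the next proposition and for Section \ref{sec:junction} we fix the following data.

\medskip
\noindent\textbf{Setting $(*)$:} The Brakke flows $\mu^j$ have compact time slices and uniformly bounded area ratios, and they converge on $\{t>0\}$ to a static cone $\bC$. The weak set flow $\cK^j$ is disjoint from $\cM^j$ and has distance function $d_j$. Finally $0<\la_j\le1$, and
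$$d_j(\cdot,1)\ge\la_j\quad\text{on }\cM^j_1\cap B_1 .$$

\begin{prop}\label{prop:harnack}
In Setting $(*)$, for each $t>1$ and $R>0$ there is $c>0$ such that $d_j(\cdot,t)\ge c\la_j$ on $\cM^j_t\cap B_R$ for all large $j$.
\end{prop}

\begin{proof}
Let $\cZ$ be the set of limits, along subsequences, of points $Y_j\in\cM^j\cap\{t\ge1\}$ with $d_j(Y_j)/\la_j\to0$. It is a closed subset of $\spt\bC\times[1,\infty)$. We must show that it has no points with $t>1$.

Suppose that $\psi$ is a barrier and that $\{\psi\ge0\}$ misses $\cZ$ at time $t_1$. Then at that time $d_j\ge c\la_j$ on $\cM^j\cap\{\psi\ge0\}$ for large $j$. By Lemma \ref{lem:avoid}, $\cZ$ misses $\{\psi>0\}$ for $t_1<t<t_2$. Every smooth closed flow lies in the positivity set of an arbitrarily thin barrier, equal to $\eps^2e^{-Ct}-\dist^2$ near the flow. Hence $\cZ$ is a weak set flow. Lemma \ref{lem:avoid} with $\psi=\frac14-|x|^2-3n(t-1)$ also shows that $\cZ_1$ misses $\overline{B_{1/4}}$.

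Fix $K>0$, and suppose that $\cZ$ meets the expanding ball $\{|x|^2\le\frac1{16}+K(t-1)\}$. Let $(y,t_*)$ be an earliest point of intersection. Then $t_*>1$. By (W2), $\cZ_{t_*}$ misses the interior of the ball, so $y$ lies on its boundary and $y\ne0$. Let $\cZ'$ be a limit of parabolic dilations of $\cZ$ about $(y,t_*)$. It is a weak set flow, it contains the origin at time $0$, and it lies in $\{x\cdot y\ge0\}$ for $t\le0$. By (W4), $\cZ'_t\supset y^\perp$ for $t<0$.

On the other hand, $\cZ'_t$ lies in the support of a tangent cone to $\bC$ at $y$. That cone is invariant under translation in the direction $y$. So its support is all of $\R^{n+1}$, which is impossible for a stationary integral $n$-varifold. Since $K$ was arbitrary, the proposition follows.
\end{proof}

\section{Instability of Junctions}\label{sec:junction}

\begin{prop}\label{prop:growth}
In Setting $(*)$, suppose that $\bC$ is a junction and that $\la_j\to0$. Then
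$$\la_j^{-1}\inf\{d_j(x,4):x\in\cM^j_4\cap B_2\}\to\infty .$$
\end{prop}

The proof takes place in $\R^{n+2}$. We first show that a small cycle of codimension two can be filled in inside a small set.

\begin{lem}\label{lem:fill}
Let $\Gamma$ be a smooth, oriented, properly embedded $n$-dimensional submanifold of $B_{10}\subset\R^{n+2}$, and suppose that $\gamma=\cH^n(\Gamma)$ is sufficiently small. Then there is an integral $(n+1)$-current $F$ in $B_9$, of mass at most $C\gamma$, with $\partial F=\Gamma$ in $B_9$. Moreover, $\spt F\cap\overline{B_6}$ is covered by finitely many open balls which meet $\Gamma$ and whose radii satisfy $\sum r_i^n\le C\gamma$.
\end{lem}

\begin{proof}
Let $F$ minimize mass subject to $\partial F=\Gamma$ in $B_9$. The relative isoperimetric inequality gives the mass bound. Let $x\in\spt F\cap\overline{B_6}$. We claim that $\cH^n(\Gamma\cap B_r(x))>\eps_0r^n$ for some $r\le1$, where $\eps_0=\eps_0(n)>0$. The lemma then follows from Vitali's covering lemma and compactness.

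Suppose not. Then $x\notin\Gamma$, so $F$ is minimizing near $x$ and has density at least one there. Let $a(r)$ be the mass of $F$ in $B_r(x)$. Minimality and the isoperimetric inequality give
$$a(r)^{n/(n+1)}\le C\big(a'(r)+\eps_0r^n\big)\qquad\text{for a.e. }r\le1 .$$
Choose $c_0=c_0(n)$ small, and then $\eps_0$ small. Then $(a^{1/(n+1)})'\ge2c_0$ for a.e.\ $r$ with $a(r)\ge(c_0r)^{n+1}$. The last inequality holds for small $r$, so it holds up to $r=1$. This contradicts the mass bound when $\gamma$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
Let $R=100n$. By Proposition \ref{prop:harnack}, after multiplying $\la_j$ by a fixed constant we may assume that $d_j(\cdot,2)\ge\la_j$ on $\cM^j_2\cap B_{2R}$. Suppose that the conclusion fails. After passing to a subsequence, there are $K\ge1$ and $y_j\in\cM^j_4\cap B_2$ with
$$d_j(y_j,4)\le K\la_j .$$
We usually omit the index $j$. Constants $c$ and $C$ may depend on $K$, $\bC$ and the area ratios, but not on $j$. Put $\rho(x,t)=\dist(x,\cM_t)$.

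\medskip
\noindent\textbf{Step 1: A smooth flow in the gap.}
Let $v$ solve the level set equation for $t\ge2$, with initial value
$$v(\cdot,2)=\max\Big\{\min\Big(1,\frac{\rho}{\la}\Big),\ \frac{\rho}{\rho+d}\Big\}.$$
Then $v=0$ on $\cM$ and $v=1$ on $\cK$ for all $t\ge2$. On $B_{R+1}$ we have $\rho+d\ge\la$ at time $2$, so there $v(\cdot,2)=\min(1,\rho/\la)$. By \eqref{eq:clearing}, the set $\{\rho(\cdot,2)<\la\}\cap B_{R+1}$ has volume at most $C\la$.

Mollify the initial value and solve the regularized equation
$$\partial_t\tilde v=\Big(\delta_{ik}-\frac{\partial_i\tilde v\,\partial_k\tilde v}{\eps^2+|\nabla\tilde v|^2}\Big)\partial_i\partial_k\tilde v .$$
By \cite{ES}, its solutions are smooth and converge locally uniformly to the level set solution as $\eps\to0$. The latter depends continuously on its initial value in the uniform norm. So we may choose $\eps\le1/200$ and $\tilde v$ such that $|\tilde v-v|\le1/10$ on $B_R\times[2,4]$ and
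\begin{equation}\label{eq:initial}
\sup_{B_R}|\nabla\tilde v(\cdot,2)|\le\la^{-1},\qquad\int_{B_R}|\nabla\tilde v(\cdot,2)|\le C .
\end{equation}

The graphs $N_t\subset\R^{n+2}$ of $\tilde v(\cdot,t)/\eps$ move by mean curvature. The function
$$w=\la^{-1}\big(\eps^2+|\nabla\tilde v|^2\big)^{-1/2}$$
is a multiple of the vertical component of the unit normal $\mathbf n$, so $(\partial_t-\Delta)w=|A|^2w$ on $N_t$. At time $2$ we have $w\ge1/2$ over $B_R$. The maximum principle gives
$$w\ge\frac{R^2-|x|^2-2(n+1)(t-2)}{2R^2}\ge\frac14\qquad\text{over }B_{21}\times[2,4].$$
So $|\nabla\tilde v|\le4/\la$ there. Since $\tilde v\le1/10$ on $\cM$, it follows that
\begin{equation}\label{eq:rho}
\rho\ge\la/40\qquad\text{on }\{\tilde v\ge1/5\}\cap(B_{20}\times[2,4]).
\end{equation}

Consider at time $4$ the segment from $y_j$ to a nearest point of $\cK_4$. It has length at most $K\la$, and along it $\tilde v$ takes all values in $[0.1,0.9]$. The values taken at points where $|\nabla\tilde v|\le1/(10K\la)$ have measure at most $0.1$. So a set of values $s\in[0.3,0.7]$ of measure at least $0.3$ is attained at points of the segment where $w\le10K$. By \eqref{eq:initial}, the area of $N_2$ over $B_R$ is at most $C/\eps$. Hence we can choose such an $s$ for which the area of $N_2$ in $B_R\times[s/\eps-R,s/\eps+R]$ is at most $C$.

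Translate $N_t$ downward by $s/\eps$. From now on balls are taken in $\R^{n+2}$, and $\rho$ is regarded as the distance to the weak set flow $\cM\times\R$. By Brakke's local area bound and the local monotonicity formula \cite[Chapter 4]{Eck},
\begin{equation}\label{eq:areaN}
\cH^{n+1}(N_t\cap B_r(x))\le Cr^{n+1}\qquad\text{for }x\in B_{20},\ r\le1,\ t\in[3,4].
\end{equation}
On $N_t\cap B_{20}$ we have $\tilde v\ge s-20\eps\ge1/5$. So \eqref{eq:rho} applies there, and in particular $N_t\cap B_{20}$ misses $\cM_t\times\R$. Define
$$\ell=\log(4w)+\log(40\rho/\la).$$
Both terms are nonnegative. By Lemma \ref{lem:log},
\begin{equation}\label{eq:ell}
(\partial_t-\Delta)\ell\ge|A|^2\qquad\text{weakly on }N_t\cap B_{20},\quad t\in[3,4].
\end{equation}
By construction there is a point of $N_4\cap B_3$ where $\ell\le\ell_0/2$, with $\ell_0=4\log(40K)$.

\medskip
\noindent\textbf{Step 2: Integral estimates.}
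We write $\iint_E$ for integration over $N_t\cap E$ and $t\in[3,4]$. For $a\ge1$, let $f=(1-\ell/a)_+$. By \eqref{eq:ell}, $f$ is subcaloric and
$$(\partial_t-\Delta)f^2\le-2|\nabla f|^2-2a^{-1}f|A|^2 .$$
Integrate against a fixed cutoff, use \eqref{eq:areaN}, and replace $a$ by $2a$. This gives
\begin{equation}\label{eq:energy}
\iint_{B_{15}\cap\{\ell\le a\}}a^{-2}|\nabla\ell|^2+a^{-1}|A|^2\le C .
\end{equation}
The mean value inequality for subcaloric functions \cite[Chapter 4]{Eck}, applied to $f$ with $a=\ell_0$, gives
\begin{equation}\label{eq:mass}
\iint_{B_4\cap\{\ell\le\ell_0\}}1\ge c .
\end{equation}
To justify these computations, first mollify $\log\rho$ in spacetime using only earlier times. By \eqref{eq:onesided}, the upper bound for $\ell$ at the chosen point persists up to an arbitrarily small error.

For $I\ge1$, let $\eta=1$ where $\ell\le\ell_0$, and let $\eta=\big(1-I^{-1}\log(\ell/\ell_0)\big)_+$ elsewhere. Summing \eqref{eq:energy} over dyadic values of $a$ gives
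\begin{equation}\label{eq:eta}
\iint_{B_{15}}|\nabla\eta|^2\le\frac CI,\qquad\iint_{B_{15}\cap\{\eta>0\}}|A|^2\le C(I).
\end{equation}

\medskip
\noindent\textbf{Step 3: A flat sheet with small boundary.}
Let $\Pi_1,\dots,\Pi_k$ be distinct hyperplanes through the origin of $\R^{n+2}$ whose union contains $\spt\bC\times\R$. Let $e_i$ be a unit normal to $\Pi_i$, and let $h_i(x)=x\cdot e_i$.

Fix $I$ and let $j\to\infty$. Where $\eta>0$ we have $\rho\le C(I)\la_j$, so the support of $\eta$ converges into $\bigcup\Pi_i$. Let $\phi$ be a cutoff in $B_{15}$ whose support meets only one hyperplane $\Pi_i$. Multiply $\Delta h_i=H\cdot e_i$ by $\phi^2\eta^2h_i$ and integrate by parts. By \eqref{eq:eta},
$$\iint\phi^2\eta^2|\nabla h_i|^2\le C(\phi)\sup_{\spt(\phi\eta)}|h_i|\iint_{B_{15}}\big(1+|\nabla\eta|+\eta|A|\big)\to0 .$$
By \eqref{eq:areaN}, the part of $N_t\cap B_{15}$ within distance $\tau$ of the intersections of the hyperplanes has area at most $C\tau$. Therefore, on $B_{10}$,
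\begin{equation}\label{eq:normals}
\dist\Big((x,\mathbf n),\ \bigcup_i\Pi_i\times\{\pm e_i\}\Big)\to0\quad\text{in measure with respect to }\eta\,d\cH^{n+1}dt .
\end{equation}

For each vector $e$ among the $\pm e_i$, choose a smooth function $\psi_e$ from the unit sphere to $[0,1]$. We require that it equal one near $e$, vanish near the other vectors $\pm e_i$, and be supported in $\{\mathbf n\cdot e>1/2\}$. By \eqref{eq:mass} and \eqref{eq:normals}, after passing to a subsequence there is $e$ with
$$\iint_{B_4\cap\{\ell\le\ell_0\}}\psi_e(\mathbf n)\ge c .$$
Let $h(x)=x\cdot e$. Let $\beta:\R\to[0,1]$ be a cutoff which equals one on $[-\frac12,\frac12]$ and is supported in $[-1,1]$. Set
$$\zeta=\eta\,\psi_e(\mathbf n)\,\beta(Ih).$$
By \eqref{eq:eta} and \eqref{eq:normals},
$$\iint_{B_{10}}\eta\,|\nabla(\psi_e(\mathbf n))|\le C\Big(\iint_{B_{10}\cap\{\eta>0\}}|A|^2\Big)^{1/2}\Big(\iint_{B_{10}\cap\{D\psi_e(\mathbf n)\ne0\}}\eta\Big)^{1/2}\to0 .$$
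The integral of $\eta\,\psi_e(\mathbf n)$ over $B_{10}\cap\{|h|\ge1/(2I)\}$ also tends to zero. Hence
$$\limsup_{j\to\infty}\iint_{B_{10}}|\nabla\zeta|\le CI^{-1/2},\qquad\liminf_{j\to\infty}\iint_{B_4}\zeta\ge c,$$
with $c$ independent of $I$.

Now let $I=I_j\to\infty$ slowly. Using \eqref{eq:static} and \eqref{eq:areaN}, choose $t_j\in[3,4]$ such that
$$\int_{N_{t_j}\cap B_{10}}|\nabla\zeta|\to0,\qquad\int_{N_{t_j}\cap B_4}\zeta\ge c,$$
and such that $V_j=\mu^j_{t_j}\times\R$ is an integral varifold with $\int_{B_{10}}|H|^2\,dV_j\to0$. By Allard's compactness theorem, $V_j\to\bC\times\R$ as varifolds in $B_{10}$.

Approximate $\eta$ on $N_{t_j}$ by a smooth function and apply the coarea formula to $\zeta$. A suitable superlevel set is a smooth domain $\Sigma_j\subset N_{t_j}\cap B_{10}$, with relative boundary $\Gamma_j$, such that
\begin{equation}\label{eq:sheet}
\cH^n(\Gamma_j)\to0,\qquad\cH^{n+1}(\Sigma_j\cap B_4)\ge c,\qquad\mathbf n\cdot e\ge\tfrac12\ \text{ and }\ |h|\le I_j^{-1}\ \text{ on }\Sigma_j .
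\end{equation}

\medskip
\noindent\textbf{Step 4: The sheet separates the flow.}
Let $F_j$ be the filling of $\Gamma_j$ given by Lemma \ref{lem:fill}. In $B_6$, the cycle $\Sigma_j-F_j$ is the boundary of an integer valued function $\chi_j$. This function is locally constant off $\overline{\Sigma_j}\cup\spt F_j$, a set which lies in a slab $\{|h|\le\tau_j\}$ with $\tau_j\to0$. So $\chi_j$ is constant on each side of the slab.

The two constants are different. Indeed, let $\omega$ be the pullback to $\R^{n+2}$ of the volume form of $e^\perp$, multiplied by a nonnegative cutoff on $e^\perp$ which equals one on the ball of radius $4$ and is supported in the ball of radius $5$. The value of $\Sigma_j-F_j$ on $\omega$ in $B_6$ is a fixed multiple of the difference of the two constants. It is at least $c/2-o(1)$, by \eqref{eq:sheet} and the mass bound for $F_j$.

Let $\Omega_j$ be the set where $\chi_j$ takes the value that it has above the slab. Using the balls of Lemma \ref{lem:fill} and the area ratios of $V_j$, choose smooth functions $0\le\xi_j\le1$ which vanish near $\spt F_j\cap\overline{B_6}$ and satisfy
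$$\int(1-\xi_j)+|\nabla\xi_j|\,dV_j\le C\sum_i r_i^n\to0 .$$
Let $\phi=(25-|x|^2)_+^2$. The support of $V_j$ misses $\overline{\Sigma_j}$, so the vector field $1_{\Omega_j}\xi_j\phi\,e$ is $C^1$ near that support. The first variation formula gives
$$\int_{\Omega_j}\xi_j\,(25-|x|^2)_+\,(h-x^\perp\cdot e)\,dV_j\to0 .$$
Since $V_j$ converges to a cone, $x^\perp\to0$ in $L^1(V_j\lfloor B_5)$. In the limit,
$$\int_{\{h>0\}}(25-|x|^2)_+\,h\ d(\bC\times\R)=0 .$$
So $\bC\times\R$ has no mass in $\{h>0\}$. The same argument applies below the slab. Hence $\bC$ is supported in a hyperplane, which contradicts the definition of a junction.
\end{proof}

\section{Partial Regularity and Brakke Equality}\label{sec:proofs}

\subsection{Static Points}

In this subsection $u$ and $\mu$ are as in Theorem \ref{thm:nonplanar}. We restrict attention to a compact interval of positive times, so that the area ratios are bounded by some $\Lambda$.

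For $\kappa>0$, let $\mathcal C_\kappa$ be the set of static cones with area ratios at most $\Lambda$ whose distance from every static planar flow is at least $\kappa$. Let $\mathcal J_\kappa$ be the set of junctions in $\mathcal C_\kappa$. Both sets are compact. Let $E_\kappa$ be the set of points all of whose tangent flows lie in $\mathcal C_\kappa$. We call an integer $i\ge1$ an \emph{$\eps$-junction scale} at $X$ if $\mu^{X,2^{-i}}$ is within $\eps$ of $\mathcal J_\kappa$.

\begin{lem}\label{lem:sparse}
For all $\kappa,\beta>0$ there is $\eps>0$ with the following property. For each $X\in E_\kappa$ there are infinitely many $k$ such that at most $\beta k$ of the integers $i\le k$ are $\eps$-junction scales at $X$.
\end{lem}

\begin{proof}
Translate $X$ to $(0,0)$. Let $d_\delta$ be the distance to the weak set flow $\{|u|\ge\delta\}$, and set
$$a_\delta(i)=2^i\inf\big\{d_\delta(x,4^{-i}):x\in\cM_{4^{-i}}\cap B_{2^{-i}}\big\}.$$
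Proposition \ref{prop:harnack} and compactness give $c=c(n,\Lambda)\in(0,1)$ such that
\begin{equation}\label{eq:step1}
a_\delta(i-1)\ge c\min(a_\delta(i),1)
\end{equation}
whenever $\mu^{X,2^{-i}}$ is sufficiently close to a static cone. Thus \eqref{eq:step1} holds for all $\delta$ and all $i>i_0$, where $i_0$ depends on $X$. Choose $K$ with $\log(1/c)\le\frac12\beta\log K$. Proposition \ref{prop:growth} and the compactness of $\mathcal J_\kappa$ give $\eps\in(0,1)$, independent of $X$ and $\delta$, such that
\begin{equation}\label{eq:step2}
a_\delta(i-1)\ge K\min(a_\delta(i),\eps)
\end{equation}
at every $\eps$-junction scale $i>i_0$.

For fixed $\delta$ we have $a_\delta(i)\to\infty$ as $i\to\infty$, since $u(X)=0$. We claim that for fixed $i\ge i_0$ we have $a_\delta(i)\to0$ as $\delta\to0$, provided $i_0$ is large. Put $r=2^{-i}$. The flow is close to a static cone at scale $r$, so $\cM_t$ meets $B_{r/2}$ for all $t$ slightly larger than $r^2$. By hypothesis there are points with $u\ne0$ arbitrarily near any point of $\cM$. Apply (W2) to $\cM$ and to the sets $\{|u|\ge\delta\}$, and let $t\downarrow r^2$. We find points of $\cM_{r^2}\cap B_r$ arbitrarily close to $\{u(\cdot,r^2)\ne0\}$. This proves the claim.

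Let $k=k(\delta)$ be the least integer $k\ge i_0$ with $a_\delta(k)\ge\eps$. Then $k\to\infty$ as $\delta\to0$. Suppose that $k>i_0$, and let $J$ be the number of $\eps$-junction scales in $(i_0,k]$. By \eqref{eq:step1} and \eqref{eq:step2},
$$\eps>a_\delta(i_0)\ge\eps\,c^{\,k}K^J .$$
So $J\le\beta k/2$. Hence $J+i_0\le\beta k$ for small $\delta$.
\end{proof}

\begin{prop}\label{prop:dimension}
The set of points at which every tangent flow is a static nonplanar cone has parabolic Hausdorff dimension at most $n-1$.
\end{prop}

\begin{proof}
The tangent flows at a point form a compact set, so it suffices to treat $E_\kappa$. We sort points by their junction scales, as in the covering argument of \cite{CHN}. Fix $s>n-1$. We will choose $\gamma=2^{-p}$, then $\beta$, and then take $\eps$ from Lemma \ref{lem:sparse}.

Given $\eps'>0$, write $E_\kappa$ as a countable union of sets $E$ with two properties. First, $\Theta$ varies by at most $\eps'$ on $E$. Second, there is $q_0$ such that $\mu^{X,r}$ is within $\eps'$ of a tangent flow at $X$ for all $X\in E$ and $r\le\gamma^{q_0}$.

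If $\eps'$ is small enough, then the following holds for $X\in E$ and $q\ge q_0$. If $pq$ is not an $\eps$-junction scale at $X$, then $E\cap P_{\gamma^q}(X)$ lies within $\gamma^{q+1}$ of $W\times\R$ for some affine subspace $W\subset\R^{n+1}$ of dimension at most $n-3$. To see this, take counterexamples with $\eps'\to0$ and rescale by $\gamma^{-q}$. The flows converge to a cone in $\mathcal C_\kappa\setminus\mathcal J_\kappa$, whose spine has dimension at most $n-3$. By upper semicontinuity of $\Theta$, the rescaled points of $E$ converge into the product of this spine with the time axis. This is a contradiction.

So at such a scale, any subset of $E\cap P_{\gamma^q}(X)$ is covered by $C_0\gamma^{1-n}$ cylinders of radius $\gamma^{q+1}$ centered on it, where $C_0=C_0(n)$. At an arbitrary scale, $C_0\gamma^{1-n}\gamma^{-4}$ cylinders suffice. For $B\subset\{q_0,\dots,q-1\}$, let $E(q,B)$ consist of the points of $E$ for which $B$ is exactly the set of $l$ in this range such that $pl$ is an $\eps$-junction scale. By induction, $E(q,B)$ is covered by
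$$C(E)\,(C_0\gamma^{1-n})^q\,\gamma^{-4|B|}$$
cylinders of radius $\gamma^q$.

Let $E(q)$ be the union of the sets $E(q,B)$ with $|B|\le2\beta pq$. There are at most $2^q$ such $B$. Choose $\gamma$ with $C_0\gamma^{s+1-n}\le1/4$, and then $\beta$ with $\gamma^{-8\beta p}\le3/2$. The $s$-th powers of the radii in the resulting cover of $E(q)$ sum to at most $C(E)(3/4)^q$. By Lemma \ref{lem:sparse}, each point of $E$ lies in infinitely many $E(q)$. Hence $\HP^s(E)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonplanar}}

If $\cD(P_r(X))=o(r^n)$, then all tangent flows at $X$ are static. Proposition \ref{prop:dimension} takes care of these points. It remains to show, for each $\eps>0$, that $\HP^n$-almost every point of
$$Z=\Big\{X:\limsup_{r\to0}r^{-n}\cD(P_r(X))>\eps\Big\}$$
has a planar tangent flow.

By Vitali's covering lemma, $\HP^n(Z)<\infty$. Since $\mu(P_r)\le Cr^{n+2}$, it follows that $\mu(Z)=0$. By Lusin's theorem it suffices to consider a compact set $Z_0\subset Z$ on which $\Theta$ is continuous. By the density theorem \cite[2.10.19]{Fed}, at $\HP^n$-almost every $X\in Z_0$ we have
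\begin{equation}\label{eq:density}
\cD(P_r(X)\setminus Z_0)=o(r^n).
\end{equation}
Fix such an $X$. Since $\mu(Z_0)=0$, we get $\int_{P_r(X)}|H|^2\,d\mu=o(r^n)$.

Take a tangent flow $\mu'$ along radii with $\cD(P_r(X))\ge\eps r^n$. It has $H=0$, and its dissipation $\cD'=-\partial_t\mu'$ is nonzero. For $t<0$ it is self-similar and stationary, so it equals a cone $\bC$ of density $\Theta(X)$. For all $t$ we have $\mu'_t\le\bC$, and the projection of $\cD'$ to $\R^{n+1}$ is at most $\bC$.

Let $(y,t)\in\spt\cD'$. By \eqref{eq:density}, it is a limit of rescaled points of $Z_0$. So the Gaussian density of $\mu'$ at $(y,t)$ is at least $\Theta(X)$. Since $\mu'_t\le\bC$, the density of $\bC$ at $y$ is at least $\Theta(X)$, and $y$ lies in the spine. The spine therefore carries the projection of $\cD'$, and so it has positive $\bC$ measure. Hence it has dimension $n$, and $\mu'$ is planar. \qed

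\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

Let $U=\{u>0\}$. The slices of $\{u=0\}$ have measure zero, so $t\mapsto1_{U_t}$ is continuous in $L^1$. Hence $1_U$ is locally constant off $\cM$, up to a null set. Theorem \ref{thm:nonplanar} applies to $\mu$.

We first show that a point $X$ with a multiplicity one planar tangent flow is regular. By Brakke's regularity theorem \cite{Bra}, the rescaled slices at time $-1$ are smooth graphs over large parts of the plane. So $1_U$ takes different values on the two sides of the plane. This persists at all times, since the rescaled supports converge into the plane. By lower semicontinuity of perimeter, the tangent flow is a static multiplicity one plane. Brakke's theorem now shows that $X$ is regular.

Theorem \ref{thm:nonplanar} therefore gives the first of the following statements, and \eqref{eq:Dbound} then gives the second:
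\begin{equation}\label{eq:uncond}
\HP^n(\sing\mu\setminus\Tm)=0,\qquad m\le C\,\HP^n\lfloor\Tm .
\end{equation}
So far we have used only the General Assumption. Suppose now that $\HP^n(\Tm)=0$.

\medskip
\noindent\textbf{Proof of (1) and (2):}
By \eqref{eq:uncond}, (1) holds and $m=0$. So \eqref{eq:equality} holds for almost all $t_1$ and $t_2$. For $\phi\ge0$, the function $\mu_t(\phi)-C(\phi)t$ is nonincreasing, so \eqref{eq:equality} holds for all positive times. It holds for $t_1=0$ because the flow is smooth initially.

\medskip
\noindent\textbf{Proof of (3):}
For almost every $t$, the mean curvatures of $\nu_t$ and $\mu_t$ agree $\mu_t$-almost everywhere. This is the locality of the mean curvature of integral varifolds \cite{Sch,Men}. By Brakke's inequality for $\nu$ and equality for $\mu$,
$$\nu_t(\R^{n+1})\le\mu_0(\R^{n+1})-\int_0^t\!\!\int|H|^2\,d\mu_s\,ds=\mu_t(\R^{n+1}).$$
Since $\nu_t\ge\mu_t$, the two measures are equal.

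\medskip
\noindent\textbf{Proof of (4):}
Let $Y\in\{u=0\}$ have time in $(0,T)$. Choose $Y_j\to Y$ with $u(Y_j)\ne0$, and put $s_j=u(Y_j)/2$. Let $\nu^j$ and $\chi^j$ be given by Theorem \ref{thm:ilmanen} with $F=\{u(\cdot,0)>s_j\}$. By (W5), $\chi^j=1$ on $\{u>s_j\}$ and $\chi^j=0$ on $\{u<s_j\}$. So the support of $\nu^j$ meets the segment from $Y$ to $Y_j$.

A subsequence of $\nu^j$ converges to a Brakke flow $\nu$ with $\nu_0=\mu_0$, whose support contains $Y$. For each $t<T$, the functions $\chi^j_t$ are bounded in BV and converge in measure to $1_{U_t}$. So $\nu_t\ge\mu_t$. By (3), $\nu=\mu$ and $Y\in\cM$.

Conversely, the slices of $\{u=0\}$ are null, so every point of $\cM$ lies in the closures of both $\{u>0\}$ and $\{u<0\}$. Thus for $t<T$,
$$\{u=0\}\subset\cM\subset\partial\{u\ge0\}\cap\partial\{u\le0\}.$$
Both boundaries lie in $\{u=0\}$, so all four sets coincide. \qed

\subsection{Proof of Theorem \ref{thm:planar}}

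Translate $X$ to $(0,0)$. Each tangent flow at $X$ is supported in a hyperplane for all times. So for small $\eps$, the set $\cM_0\cap B_\eps$ lies in a slab $S_\eps$, centered at the origin, of width $o(\eps)$. The function $1_{U_0}$ is almost everywhere constant on each of the two components of $B_\eps\setminus S_\eps$.

Define $F^\eps$ by changing $1_{U_0}$ on $S_\eps\cap B_\eps$ to its value on one of these components. The perimeter of $F^\eps$ in the open ball $B_\eps$ is at most $\omega_n\eps^n$, where $\omega_n$ is the volume of the unit $n$-ball. Its perimeter measure is supported in $\cM_0\cup\overline{S_\eps\cap B_\eps}$ and has uniformly bounded area ratios. Let $\nu^\eps$ and $\chi^\eps$ be given by Theorem \ref{thm:ilmanen} with $F=F^\eps$.

We claim that there is $r_0>0$ such that
\begin{equation}\label{eq:hole}
\nu^\eps_{r^2}(B_r)\le\tfrac32\omega_nr^n\qquad\text{whenever }r=2^i\eps\le r_0,\quad i=0,1,2,\dots
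\end{equation}
If not, there are $\eps_j\le r_j\to0$ such that $r_j$ is the least radius $2^i\eps_j$ at which the inequality fails. Rescale $\nu^{\eps_j}$ by $1/r_j$, and pass to a limit $\nu'$ on $t\ge0$. The measure $\nu'_0$ is supported in a hyperplane $\Pi$. By comparison with spheres, so is every $\nu'_t$. The mean curvature of an integral varifold is normal \cite{Bra}, so the constancy theorem gives $\nu'_t=k(t)\cH^n\lfloor\Pi$ for almost every $t$, with $k(t)$ an integer. In particular $H=0$, and $\nu'_t$ is nonincreasing in $t$.

If $r_j=\eps_j$ infinitely often, then $\nu'_0(B_1)\le\omega_n$. Otherwise the minimality of $r_j$ gives $\nu'_{1/4}(B_{1/2})\le\frac32\omega_n2^{-n}$. In both cases $k(t)\le1$ for almost every $t>1/4$. So $\nu'_1(\overline{B_1})\le\omega_n$, which contradicts the failure of \eqref{eq:hole} at $r_j$. This proves the claim.

Fix a small $r\le r_0$, and let $\eps=2^{-i}r$ with $i\to\infty$. For each $\delta>0$, we eventually have $\overline{B_\eps}\subset\{|u(\cdot,0)|<\delta\}$. Then (W5) gives $\chi^\eps=1_U$ on $\{|u|\ge\delta\}$. Since $\{u(\cdot,r^2)=0\}$ is null and the functions $\chi^\eps_{r^2}$ are bounded in BV, they converge to $1_{U_{r^2}}$ in $L^1$. By \eqref{eq:hole} and lower semicontinuity,
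$$\mu_{r^2}(B_r)\le\tfrac32\omega_nr^n\qquad\text{for all small }r .$$
As above, each tangent flow at $X$ is a hyperplane with a nonincreasing integer multiplicity. So that multiplicity is at most one for $t>0$. If the tangent flow is static, then $X$ is regular by Brakke's theorem. \qed

\subsection{Proof of Corollary \ref{cor:defect}}

The upper bound for $m$ is \eqref{eq:uncond}. For the lower bound, let $X\in\sing\mu\setminus\cN$. By Theorem \ref{thm:nonplanar}, after discarding an $\HP^n$-null set we may assume that all tangent flows at $X$ are planar. By Section \ref{sec:proofmain}, their multiplicity is at least two for $t<0$. By Theorem \ref{thm:planar}, it is at most one for $t>0$. So $X$ belongs to
$$Z'=\Big\{X:\liminf_{r\to0}r^{-n}\cD(P_r(X))\ge\omega_n\Big\}.$$
By Vitali's covering lemma, $\HP^n\lfloor Z'\le C\,\cD\lfloor Z'$. In particular $\HP^n(Z')<\infty$. So $\mu(Z')=0$, and $\cD=m$ on $Z'$. This proves the lower bound.

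Finally, (1) implies (3) by Theorem \ref{thm:main}. If $\HP^n(\cN)=0$, then (3) implies (2) by the lower bound, since (3) gives $m=0$. And (2) implies (1) because $\Tm\subset\sing\mu$. \qed

\begin{thebibliography}{99}

\bibitem{AA} W. K. Allard and F. J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. \textbf{34} (1976).

\bibitem{BK} R. H. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{Bra} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem{CHN} J. Cheeger, R. Haslhofer, and A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis, and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. \textbf{237} (2024).

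\bibitem{Eck} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. \textbf{33} (1991).

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985).

\bibitem{HW20} O. Hershkovits and B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem{HW23} O. Hershkovits and B. White, \emph{Avoidance for set-theoretic solutions of mean-curvature-type flows}, Comm. Anal. Geom. \textbf{31} (2023).

\bibitem{Ilm94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108} (1994), no. 520.

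\bibitem{Ilm95} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, 1995, arXiv:2601.21133.

\bibitem{Ish} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. \textbf{38} (1995).

\bibitem{LW} Y. T. Liu and M. Workman, \emph{Parabolic rectifiability of the Brakke flow}, arXiv:2606.22441.

\bibitem{Men} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. \textbf{23} (2013).

\bibitem{MS} J. Metzger and F. Schulze, \emph{No mass drop for mean curvature flow of mean convex hypersurfaces}, Duke Math. J. \textbf{142} (2008).

\bibitem{Mot} K. Motegi, \emph{Non-uniqueness of Brakke flows starting from minimal surfaces with singularities}, arXiv:2608.13531.

\bibitem{Pay} A. Payne, \emph{Mass drop and multiplicity in mean curvature flow}, arXiv preprint, September 2020.

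\bibitem{Sch} R. Sch\"atzle, \emph{Lower semicontinuity of the Willmore functional for currents}, J. Differential Geom. \textbf{81} (2009).

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981).

\bibitem{ST} S. Stuvard and Y. Tonegawa, \emph{Dynamical instability of minimal surfaces at flat singular points}, arXiv:2008.13728.

\bibitem{Wh97} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997).

\bibitem{Wh00} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{Wh24} B. White, \emph{The avoidance principle for noncompact hypersurfaces moving by mean curvature flow}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\end{thebibliography}

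\end{document}
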